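\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[A two-variable limit law]{A two-variable limit law for the
Hausel--Rodriguez-Villegas polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

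\begin{abstract}
We find the large rank limit of all joint moments of the coefficients of
the two-variable Hausel--Rodriguez-Villegas polynomials and of their
twisted analogues. The scale is $n^{5/4}$, and the limit is a probability
law on the plane that depends neither on the genus nor on the twist. It
comes from the most singular terms of a loop equation. Each coordinate is
a multiple of the mean distance from a point of the Brownian sphere, and
the moments of their difference are given by $\psi$-class intersection
numbers.
\end{abstract}

\subjclass[2020]{14H60, 14N35, 14H10; 05A16, 60F05}

\maketitle
\tableofcontents

\section{Introduction}
\label{sect:intro}

In this paper we determine the asymptotic shape, as the rank grows, of
the \emph{two-variable} polynomials of Hausel and Rodriguez-Villegas
\cite{HRV1}. Fix integers $g,p\ge0$ such that $\ell=2g-2+p>0$. Writing
$a$ and $l$ for the arm and leg lengths of a cell of a partition
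$\lambda$, put
$$
\Omega(z,w;T)=\sum_\lambda T^{|\lambda|}\prod_{\square\in\lambda}
\frac{(-z^{2a}w^{2l})^p\,(z^{2a+1}-w^{2l+1})^{2g}}
{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})},
$$
and define $H_n$ by
\begin{equation}
\label{eq:Hn}
\sum_{n\ge1}(-1)^{pn}H_n(z,-w)T^n
=(z^2-1)(1-w^2)\sum_{k\ge1}\frac{\mu(k)}{k}\log\Omega(z^k,w^k;T^k),
\end{equation}
where $\mu$ is the M\"obius function. Each
$H_n(z,w)=\sum h_n(i,j)z^iw^j$ is a Laurent polynomial \cite{Mel,MO}.
These are the refined BPS invariants of a local curve \cite{CDP,Moz}.
For $p=0$, let $M_n$ be the twisted $GL_n$ character variety of a curve
of genus $g$. It has dimension $d_n=(2g-2)n^2+2$, and is diffeomorphic to
the moduli space of stable Higgs bundles of rank $n$ and coprime degree.
The conjecture of \cite{HRV1} is that
\begin{equation}
\label{eq:HRVconj}
h_n(i,j)=\dim \mathrm{Gr}^W_{d_n+i-j}H^{d_n-j}(M_n).
\end{equation}
Its consequence $\sum_ih_n(i,j)=\dim H^{d_n-j}(M_n)$ is a theorem of
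Schiffmann and Mellit \cite{Sch,Mel}.

The limit is described by a recursion that involves neither $g$ nor $p$.
Let $J(V)=V-V^3$ and $I=\{2,\dots,n\}$. We define power series
$\varpi_n(V_1,\dots,V_n)$ in $e_1,e_2$, without constant term and with
$\varpi_n$ divisible by $(e_1e_2)^{n-1}$, by
\begin{equation}
\label{eq:rec}
\varpi_n(V_1,V_I)=\frac1{V_1}\sum_{V_0\in\{1,V_1,\dots,V_n\}}
\Res_{V=V_0}\frac{\cS_n(V,V_I)\,V\,dV}{(1-V^2)(V_1^2-V^2)},
\end{equation}
where
\begin{multline}
\label{eq:Sn}
\cS_n(V,V_I)=\varpi_{n+1}(V,V,V_I)
+\sum_{I'\sqcup I''=I}\varpi_{|I'|+1}(V,V_{I'})\,
\varpi_{|I''|+1}(V,V_{I''})\\
+\frac{e_1+e_2}{2V}\frac{\partial}{\partial V}
\big(\varpi_n(V,V_I)+\delta_{n,1}J(V)\big)
-e_1e_2\sum_{i\in I}
\frac{\varpi_{n-1}(V,V_{I\setminus\{i\}})+\delta_{n,2}J(V)}{(V^2-V_i^2)^2}.
\end{multline}
The recursion runs upward in the degree in $e_1,e_2$ and, in each degree,
downward in $n$. The coefficients are rational functions, regular for
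$\mathrm{Re}\,V_i>0$. Let $E_N$ be the part of degree $N$ of
$$
E(e_1,e_2)=\frac2{27}+\cS_1(1)
=\frac2{27}-(e_1+e_2)+\frac{11(e_1+e_2)^2-e_1e_2}{16}+\cdots .
$$
Finally, let $(Z_t)_{0\le t\le1}$ be the head of the Brownian snake driven
by a normalized Brownian excursion, and put
$D=\int_0^1(Z_t-\min Z)\,dt$. This is the mean distance from the
distinguished point of the Brownian sphere \cite{LG}. We can now state our
result.

\begin{thm}
\label{thm:main}
There is a random vector $(X,Y)$ in $\bR^2$, unique in law, whose moments
are given by
\begin{equation}
\label{eq:moments}
\bE\,e^{e_1X+e_2Y}=18\sqrt\pi\sum_{N\ge0}
\frac{E_N(e_1,e_2)}{\Gamma\big(\frac{5N-6}4\big)}.
\end{equation}
For every $(g,p)$ with $\ell>0$ there are constants $A,L>0$ and $0<T_c<1$
such that $H_n(1,1)\sim A\,n^{-7/2}T_c^{-n}$ and, for all $k,m\ge0$,
\begin{equation}
\label{eq:main}
\lim_{n\to\infty}\sum_{i,j}\frac{h_n(i,j)}{H_n(1,1)}
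\Big(\frac{i}{Ln^{5/4}}\Big)^k\Big(\frac{j}{Ln^{5/4}}\Big)^m
=\bE\,[X^kY^m].
\end{equation}
Each of $X$ and $Y$ has the law of $3\cdot2^{1/4}D$. The law of $X-Y$ is
symmetric, and for $h\ge1$
\begin{equation}
\label{eq:psi}
\bE\,(X-Y)^{2h}=\frac{4\sqrt\pi\,(2h)!\,(27/4)^h}
{(3h-2)!\;\Gamma\big(\frac{5h-3}2\big)}
\int_{\overline{\mathcal M}_{h,3h-1}}\psi_1^2\cdots\psi_{3h-2}^2 .
\end{equation}
\end{thm}

The theorem is unconditional. We do not prove that the $h_n(i,j)$ are
non-negative, so (\ref{eq:main}) is a statement about moments. Wherever
non-negativity is available, the method of moments turns it into weak
convergence.

\begin{cor}
Let $g\ge2$ and $p=0$. If {\rm(\ref{eq:HRVconj})} holds, then the
normalized mixed Hodge numbers of $M_n$, placed at the points
$(i,j)/(Ln^{5/4})$, converge weakly to the law of $(X,Y)$. Without any
assumption, the normalized Betti numbers $\dim H^{d_n-j}(M_n)$, placed at
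$j/(Ln^{5/4})$, converge weakly to the law of $3\cdot2^{1/4}D$.
\end{cor}

Keeping both variables gives two pieces of information that no marginal
contains. First, the gradings remain dependent in the limit. Formula
(\ref{eq:moments}) gives
$$
\bE X=\frac{9\sqrt\pi}{2\Gamma(3/4)},\qquad
\bE X^2=\frac{99\sqrt\pi}4,\qquad \bE XY=\frac{189\sqrt\pi}8,
$$
so the correlation is about $-0.33$ in every genus. Second, $i-j$ is the
centered weight in (\ref{eq:HRVconj}). Thus (\ref{eq:psi}) relates the
weights for one fixed curve to intersection theory on the moduli spaces
of curves of all genera.

The problem of the asymptotic shape of the cohomology of $M_n$ was raised
in \cite{HRV2}. The Airy distribution appears there for a family of toric
hyperk\"ahler varieties, and in \cite{Rei} for noncommutative Hilbert
schemes. The law of $X$ is a different one: $\bE X^2/(\bE X)^2$ is
$1.035\ldots$, against $10/3\pi=1.061\ldots$ for the Airy distribution.
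The closest earlier work that we know concerns $g=0$ and $zw=1$, where
$\Omega$ has the critical behavior of two-dimensional gravity
\cite{CGMPS,Eyn}. Several of our tools are borrowed. The loop equation is
an instance of Nekrasov's Dyson--Schwinger equations \cite{Nek} (see also
\cite{BGG}). Its leading order is solved by the elliptic method used for
the $O(n)$ model \cite{EK}. The recursion (\ref{eq:rec}) is that of
$\beta$-ensembles \cite{CE}, and estimates on nested contours are used as
in \cite{BG}. What we add is the analysis at the critical point to all
orders in both variables, and the description of the resulting law.

Section~\ref{sect:sum} reduces (\ref{eq:main}) to a statement on a free
energy. We derive the loop equation in Section~\ref{sect:loop}, and solve
it on the spectral curve in Section~\ref{sect:curve}.
Section~\ref{sect:critical} shows that its most singular terms obey
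(\ref{eq:rec}). In the last section we construct $(X,Y)$ and identify the
laws of $X$ and of $X-Y$.

\section{The sum over partitions}
\label{sect:sum}

Put $q=z^2=e^{\eps_1}$, $t=w^2=e^{\eps_2}$, $\eta=(\eps_1+\eps_2)/2$ and
$\kappa=g-1+p\ge1$. We write $[\xi]=2\sinh(\xi/2)$ and
$\{\xi\}=2\cosh(\xi/2)$. A cell with co-arm $a'$ and co-leg $l'$ has
\emph{content} $c=a'\eps_1+l'\eps_2$. Let $\Theta_\lambda$ be the multiset
of the $2|\lambda|$ numbers $(a+1)\eps_1-l\eps_2$ and
$-a\eps_1+(l+1)\eps_2$. Define
$$
m(\lambda)=\left(\frac{-T\,\{\eta\}^{2g}}
{\{(\eps_1-\eps_2)/2\}^{2g}}\right)^{|\lambda|}
\prod_{\square\in\lambda}e^{\kappa(c+\eta)}
\prod_{\tau\in\Theta_\lambda}\frac{\{\tau-\eta\}^g}{[\tau]},
\qquad
F=\sum_{n\ge1}F_nT^n=\eps_1\eps_2\log\sum_\lambda m(\lambda).
$$
Since $\prod q^at^l=\prod e^c$, the series $\Omega(z,-w;(-1)^pT)$ is
$\sum m(\lambda)$ with $T$ multiplied by $e^{\iota(\eps)}$, where $\iota$
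is a power series without constant term.

We shall prove that $F_n$ is a power series in $\eps_1,\eps_2$, and that
there are $A_0,B>0$ and $0<T_c<1$ for which its part of degree $N$
satisfies
\begin{equation}
\label{eq:Fn}
-F_n^{(N)}=\left(\frac{A_0E_N(\eps_1,\eps_2)}
{\Gamma\big(\frac{5N-6}4\big)}+o(1)\right)
(Bn^{5/4})^N\,n^{-7/2}\,T_c^{-n}.
\end{equation}
Let us see why this is enough. The term $k=1$ of (\ref{eq:Hn}) contributes
$$
-\frac{(q-1)(t-1)}{\eps_1\eps_2}\,e^{n\iota(\eps)}F_n
$$
to $H_n(z,w)$. When $\eps$ is replaced by $\eps/(Bn^{5/4})$, the two
factors in front of $F_n$ tend to $1$ coefficientwise.

The terms $k\ge2$ contribute $O(n^{C}T_c^{-n/2})$ in each degree $N$. For
odd $k$, and for all $k$ when $g=0$, this follows from (\ref{eq:Fn}) with
$n/k$ in place of $n$. For even $k$ and $g\ge1$ we have to expand
$\log\Omega(z,w;T)$ at $z=w=1$. It suffices to do so on $N+1$ lines
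$\eps_2=-b\eps_1$ with $b$ close to $1$. On such a line the factor of a
cell is holomorphic in $\eps_1$. Its modulus is at most any prescribed
number greater than $1$, provided that $|b-1|$ and $|\lambda||\eps_1|$ are
small enough. By Cauchy's estimate, every Taylor coefficient of $\Omega$
in $\eps_1$ converges on a neighborhood of $|T|\le T_c$. The constant one
equals $1$ if $g\ge2$, and is close to
$\sum_\lambda((-1)^pT)^{|\lambda|}$ if $g=1$, so it has no zero there.
Hence the coefficient of $T^{n/k}$ in each Taylor coefficient of
$\log\Omega$ is $O(T_c^{-n/k})$, as required.

Since $E_0/\Gamma(-3/2)=1/(18\sqrt\pi)$, we have shown the following.

\begin{prop}
\label{prop:reduction}
Assume {\rm(\ref{eq:Fn})}, and put $A=A_0/(18\sqrt\pi)$ and $L=2B$. Then
$H_n(1,1)\sim An^{-7/2}T_c^{-n}$, and the limits in {\rm(\ref{eq:main})}
exist and are the numbers prescribed by {\rm(\ref{eq:moments})}. The same
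holds for the term $k=1$ of {\rm(\ref{eq:Hn})} alone.
\end{prop}

\section{The loop equation}
\label{sect:loop}

Let $B_\lambda=\sum_{\square\in\lambda}e^c$. Then
$$
D_\lambda=1-(1-q)(1-t)B_\lambda
=\sum_{\text{addable}}e^c-\sum_{\text{removable}}e^{c+2\eta},
$$
where the sums run over the cells that can be added to, or removed from,
$\lambda$. Put
$$
y_\lambda(\xi)=\frac{\prod_{\text{addable}}[\xi-c]}
{\prod_{\text{removable}}[\xi-c-2\eta]},
$$
and define $\check y_\lambda$ by the same formula with $\{\ \}$ in place
of $[\ ]$. In terms of $x=e^\xi$ we have
$y_\lambda=[\xi]e^{\varphi_\lambda(x)}$ and
$\check y_\lambda=\{\xi\}e^{\varphi_\lambda(-x)}$, where
$$
\varphi_\lambda(x)=\sum_{\square\in\lambda}\phi(\xi-c),\qquad
\phi(\xi)=\log\frac{[\xi-\eps_1][\xi-\eps_2]}{[\xi][\xi-2\eta]}
=\eps_1\eps_2\Big(\frac1{[\xi]^2}+\cdots\Big).
$$
The part of degree $N$ of $\phi$ is a rational function of $x$ that
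vanishes at $0$ and $\infty$. Its only pole is at $x=1$, and has order at
most $N$.

We use the standard formula
$\sum_{\tau\in\Theta_\lambda}e^\tau
=\overline B_\lambda+qtB_\lambda-(1-q)(1-t)B_\lambda\overline B_\lambda$
\cite[Chapter~5]{Nak}, where the bar inverts $q$ and $t$. If $\lambda^+$
is $\lambda$ with one more cell, of content $c$, this expression increases
by $e^{-c}D_\lambda+e^{c+2\eta}\overline D_{\lambda^+}$. Therefore
$\prod[\tau]$ is multiplied by the limit of
$y_\lambda(\xi-\eta)y_{\lambda^+}(\xi+\eta)$ as $\xi\to c+\eta$, and
$\prod\{\tau-\eta\}$ is multiplied by
$$
\check y_\lambda(c+\eta)\,\check y_{\lambda^+}(c+\eta)
=\check y_\lambda(c+\eta)^2\,
\frac{\{(\eps_1-\eps_2)/2\}^2}{\{\eta\}^2}.
$$
It follows that
\begin{equation}
\label{eq:ratio}
\frac{m(\lambda^+)}{m(\lambda)}=-\lim_{\xi\to c+\eta}
\frac{Te^{\kappa\xi}\,\check y_\lambda(\xi)^{2g}}
{y_\lambda(\xi-\eta)\,y_{\lambda^+}(\xi+\eta)}.
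\end{equation}

Now multiply $m(\lambda)$ by $\prod_\square e^{U(c)}$, where
$U(c)=\sum_{k\ge0}u_kc^k$. Let $\la\ \ra_U$ be the normalized average and
$F(U)$ the free energy. We call a formal series \emph{regular} if none of
its coefficients has a singularity at $\xi=0$. The \emph{loop equation}
says that
\begin{equation}
\label{eq:loop}
\left\la y_\lambda(\xi+\eta)+Te^{\kappa\xi+U(\xi-\eta)}
\frac{\check y_\lambda(\xi)^{2g}}{y_\lambda(\xi-\eta)}\right\ra_U
\quad\text{is regular.}
\end{equation}
Indeed, fix a monomial in $T$ and the $u_k$, and take $\eps$ small and
generic. In $|\xi|<1$ the first term has simple poles at the removable
cells, and the second at the addable cells. By (\ref{eq:ratio}) they
cancel in pairs $(\lambda^+,\lambda)$. So the sum is holomorphic in the
disk, and hence so are its homogeneous parts in $\eps$.

\begin{lem}
\label{lem:regular}
Every coefficient $F_n(U)$ is a power series in $\eps_1,\eps_2$.
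\end{lem}

\begin{proof}
Each homogeneous part of $e^{-nu_0}F_n(U)$ is a polynomial in
$u_1,u_2,\dots$ whose coefficients are rational in $\eps$. Suppose that
the lemma holds below $n$. For any power series $U'$,
$$
\Big\la e^{\eps_1\eps_2\sum_\square U'(c)}\Big\ra_U
=\exp\frac{F(U+\eps_1\eps_2U')-F(U)}{\eps_1\eps_2}.
$$
As $\phi$ is divisible by $\eps_1\eps_2$, the coefficient of $T^n$ in the
second term of (\ref{eq:loop}) is a power series in $\eps$. Multiply
(\ref{eq:loop}) by $e^{(\xi+\eta)/2}$ and take the residue at $\xi=0$. The
first term gives $(1-q)(1-t)\la B_\lambda\ra_U$. Thus
$$
\Big(n+\sum_{k\ge1}\frac1{k!}\frac{\partial}{\partial u_k}\Big)F_n(U)
$$
is a power series in $\eps$. This operator is invertible on polynomials in
the $u_k$, and does not involve $\eps$.
\end{proof}

Take $U$ to be a constant $u$, which amounts to replacing $T$ by $Te^u$.
Let $W_n(x_1,\dots,x_n)$ be the joint cumulant of
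$\varphi_\lambda(x_1),\dots,\varphi_\lambda(x_n)$. By
Lemma~\ref{lem:regular} it is a power series in $T,u,\eps_1,\eps_2$ that
is divisible by $(\eps_1\eps_2)^{n-1}$. In each variable its coefficients
are holomorphic on $\bP^1\setminus\{1\}$ and vanish at $0$ and $\infty$.
The residue of $\xi\,\phi(\xi-c)\,d\xi$ is $\eps_1\eps_2$, so
\begin{equation}
\label{eq:N}
\sum_{n\ge1}nF_n\,(Te^u)^n=\cN(W_1),\qquad
\cN(f)=\frac1{2\pi i}\oint\xi f\,d\xi .
\end{equation}
Let $\varphi$ be the value of $W_1$ at $\eps=u=0$. Put
$\omega_1=W_1-\varphi$, $\omega_n=W_n$ for $n\ge2$, and
$$
y=[\xi]e^{\varphi(x)},\qquad \check y=\{\xi\}e^{\varphi(-x)},\qquad
y^*=Tx^\kappa\check y^{2g}/y,\qquad \Delta=y-y^*.
$$
For every function $f$ other than $y$, we write $\check f(x)=f(-x)$.

Let $\sigma_2,\dots,\sigma_n$ be commuting variables of square zero. We
apply (\ref{eq:loop}) with $U(c)=u+\sum\sigma_i\phi(\xi_i-c)$ and expand
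the averages in cumulants. The result is that $ye^{\cA}+y^*e^{\cB}$ is
regular, where
\begin{align*}
\cA&=\log\frac{y(\xi+\eta)}{y(\xi)}
+\sum_{j\ge1}\sum_{I'\subset I}\frac{\sigma_{I'}}{j!}\,
\omega_{j+|I'|}(e^\eta x,\dots,e^\eta x,x_{I'}),\\
\cB&=u+\sum_{i\in I}\sigma_i\phi(\xi_i-\xi+\eta)
+\log\frac{y(\xi)}{y(\xi-\eta)}
+\sum_{j\ge1}\sum_{I'\subset I}\frac{\sigma_{I'}}{j!}\,
\omega_{j+|I'|}(\mathbf x,\dots,\mathbf x,x_{I'}).
\end{align*}
Here $\sigma_{I'}=\prod_{i\in I'}\sigma_i$, and the argument $\mathbf x$
stands for $2g$ times the value at $-x$ minus the value at $e^{-\eta}x$.
The constant term says that
\begin{equation}
\label{eq:leading}
y+y^*\quad\text{is regular.}
\end{equation}
Let $\fm\ne1$ be a monomial in $u,\eps_1,\eps_2$, and let
$\omega_{n,\fm}$ be its coefficient in $\omega_n$, viewed as a function of
the first variable. In view of (\ref{eq:leading}), the coefficient of
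$\sigma_I\fm$ says that
\begin{equation}
\label{eq:linear}
\Delta\cdot(\omega_{n,\fm}-g\check\omega_{n,\fm})+S_{n,\fm}
\quad\text{is regular.}
\end{equation}
The \emph{source} $S_{n,\fm}$ collects the remaining terms. It involves
finitely many $\omega_{n',\fm'}$, each with $\deg\fm'<\deg\fm$, or with
$\fm'=\fm$ and $n'>n$. All our inductions follow this order.

Suppose that $f$ is holomorphic on $\bP^1\setminus\{1\}$, vanishes at $0$
and $\infty$, and that $[\xi]f$ is regular. Then $f$ has two zeros and at
most one pole, so $f=0$. We apply this to the lowest term of the
difference of two solutions, using $\Delta=[\xi]+O(T)$, and obtain
uniqueness.

\begin{prop}
\label{prop:unique}
Equations {\rm(\ref{eq:leading})} and {\rm(\ref{eq:linear})} determine
$\varphi=O(T^{1/2})$ and the $\omega_{n,\fm}$ among the formal Laurent
series in $T^{1/2}$ whose coefficients are holomorphic on
$\bP^1\setminus\{1\}$ and vanish at $0$ and $\infty$.
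\end{prop}

\section{The spectral curve}
\label{sect:curve}

We solve (\ref{eq:leading}) with a parameter $r$ and a coordinate $v$,
taken modulo $2\pi i$. For $g=0$, put
\begin{equation}
\label{eq:curve0}
x=\frac{(1-r^2)^{-\ell}}{(1-re^v)(1-re^{-v})},\qquad
y=\frac{r(1-r^2)^\ell e^v\sqrt x}{(1-re^{-v})^\ell},\qquad
T=r^2(1-r^2)^{\ell(\ell+2)},
\end{equation}
and $b_m=\ell r^m$.

For $g\ge1$, let $\Lambda=g+\sqrt{g^2-1}$ and $|r|^2<1/\Lambda$. Put
$\nu=2g-2$, and let $\nu_m$ be $\nu$ for even $m$ and $2\kappa$ for odd
$m$. Define
$$
\theta(v)=\prod_{k\ge1\text{ odd}}(1+r^ke^v)(1+r^ke^{-v}),\qquad
G(v)=\sum_{m\ge1}\frac{2\nu_m\cosh mv}
{m(r^{-m}-r^m)(r^{2m}+r^{-2m}-2g)}.
$$
The series converges for $|\mathrm{Re}\,v|<-3\log|r|$. With $v_0=-\log r$
and $\tilde\theta(v)=\theta(v+\pi i)$, put
\begin{equation}
\label{eq:curve1}
x=e^{\xi_0}\frac{\theta}{\tilde\theta},\qquad
\check y=\frac{e^{c_0+G(v)}}{\sqrt{\theta\tilde\theta}},\qquad
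y=\frac{re^{v+c_0+G(v-2v_0)}}{\sqrt{\theta\tilde\theta}},\qquad
T=r^2e^{-\nu c_0-\kappa\xi_0},
\end{equation}
where
$$
\xi_0=G(v_0)-G(v_0+\pi i),\qquad
2c_0=2\log\theta(v_0)-G(v_0)-G(v_0+\pi i).
$$
In this case we set $b_m=\nu_mt_m$, with
$t_m=(r^m+r^{3m})/(1-2gr^{2m}+r^{4m})$.

Let $\cC$ be the image of $\mathrm{Re}\,v=0$ in the $x$-sphere. It is an
arc with ends $x_+=x(0)$ and $x_-=x(\pi i)$. The functions holomorphic in
$x$ near $\cC$ are the even functions of $v$ holomorphic near
$\mathrm{Re}\,v=0$. In both cases $y^2$ is a meromorphic function on
$\bP^1\setminus\cC$ without zeros. Its only poles are $y^2\sim x$ at
$\infty$ and $y^2\sim1/x$ at $0$. Moreover
\begin{equation}
\label{eq:Psi}
y^*(v)=y(-v),\qquad \frac y{y^*}=e^{2\Psi},\qquad
\Psi(v)=v-\sum_{m\ge1}\frac{b_m}m\sinh mv .
\end{equation}
For $g=0$ all this is read off from (\ref{eq:curve0}). For $g\ge1$ we have
$\theta(v-2v_0)=\theta(v)/(re^v)$. Hence $x$ is an even elliptic function
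of order two with periods $2\pi i$ and $4v_0$, and $x(v-2v_0)=-x(v)$. In
particular $-\cC$ is disjoint from $\cC$, and $y^2(x)=-\check y^2(-x)$.
The constants $\xi_0,c_0$ are chosen to give the stated behavior at
$v=v_0$ and $v=v_0+\pi i$. The first identity of (\ref{eq:Psi}) follows
from
$$
G(v+2v_0)+G(v-2v_0)-2gG(v)
=\kappa\log(\theta/\tilde\theta)-(g-1)\log(\theta\tilde\theta),
$$
which holds term by term. The formula for $\Psi$ comes from
$G(v-2v_0)-G(v+2v_0)$.

For fixed $re^v$, the functions $x$ and $y$ are holomorphic at $r=0$,
where $y=[\xi]$. So $\log(y/[\xi])$ is holomorphic in small $r$ on
$|\xi|=1/2$, and therefore on the whole exterior of this circle. Since
$y+y^*$ is even in $v$, Proposition~\ref{prop:unique} shows that we have
found the solution of (\ref{eq:leading}).

Each $b_m$ is a power series in $r$ with non-negative coefficients. Define
$r_c\in(0,1)$ by $\sum_mb_m(r_c)=1$. For $|r|\le r_c$ and $0<\vartheta<\pi$
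we have
$$
|\Psi(i\vartheta)-i\vartheta|\le\sin\vartheta<\min(\vartheta,\pi-\vartheta).
$$
Consequently $\Delta=y^*(e^{2\Psi}-1)$ vanishes on $\mathrm{Re}\,v=0$ only
at $v=0$ and $v=\pi i$. Both zeros are simple if $|r|<r_c$, and the second
is still simple at $r=r_c$. Let $R(x)=\sqrt{(x-x_+)(x-x_-)}$. For
$0<|r|<r_c$ the function $\Delta/R$ is thus holomorphic and non-zero near
$\cC$.

We turn to (\ref{eq:linear}). Let $\cH$ be the space of holomorphic
functions on $\bP^1\setminus\cC$ that vanish at $0$ and $\infty$. For $k$
holomorphic on a neighborhood of $\cC$ with $\cC$ removed, put
\begin{equation}
\label{eq:P}
(Pk)(x)=\frac{x}{R(x)}\,\frac1{2\pi i}
\oint\frac{R(\zeta)k(\zeta)\,d\zeta}{\zeta\,(x-\zeta)},
\end{equation}
where the contour surrounds $\cC$ closely. By Liouville's theorem, $Pk$ is
the only element of $\cH$ for which $R\cdot(Pk-k)$ is holomorphic near
$\cC$. Hence, for $f\in\cH$ and $0<|r|<r_c$, the function
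$\Delta\cdot(f-g\check f)+S$ is holomorphic near $\cC$ if and only if
\begin{equation}
\label{eq:fredholm}
f-gP\check f=-P(S/\Delta).
\end{equation}
We denote by $f_*$ the solution with right-hand side $P(1/2)$. It
corresponds to $S=y^*$, which is the source of $\omega_{1,u}$. Define
$\alpha$ by $f_*=2\alpha/v+O(1)$ at $v=0$.

\begin{lem}
\label{lem:invert}
Let $g\ge1$ and $0<|r|\le r_c$. The operator $f\mapsto f-gP\check f$ is
invertible on the bounded holomorphic functions on a small neighborhood of
$-\cC$, and its inverse is holomorphic in $r$. We have
$\alpha=-\frac14\big(1-\sum_{m\ \mathrm{even}}b_m\big)^{-1}$.
\end{lem}

\begin{proof}
The operator $f\mapsto P\check f$ is compact and holomorphic in $r$, so it
is enough to solve $f-gP\check f=P(e/2)$ for $e=0$ and $e=1$. A solution
lies in $\cH$, has at most simple poles at $v=0,\pi i$, and satisfies
$f(v)+f(-v)=2g\check f+e$. As a function on $\bP^1\setminus\cC$ it has an
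expansion
$$
f=f_0+\sum_{m\ge1}f_m(e^{-mv}+r^{4m}e^{mv}),\qquad
\check f=f_0+\sum_{m\ge1}2r^{2m}f_m\cosh mv .
$$
Choose $\alpha,\alpha'$ so that $f-\alpha\coth(v/2)-\alpha'\tanh(v/2)$ is
holomorphic on $\mathrm{Re}\,v=0$. Comparing Fourier coefficients gives
$$
-\nu f_0=2(\alpha+\alpha')+e,\qquad
(1-2gr^{2m}+r^{4m})f_m=2\big(\alpha+(-1)^m\alpha'\big).
$$
The vanishing of $f$ at $e^v=\pm1/r$ now reads
$$
(\alpha-\alpha')\sum_{m\text{ odd}}t_m=0,\qquad
f_0=-2(\alpha+\alpha')\sum_{m\text{ even}}t_m .
$$
So $2(\alpha+\alpha')\big(1-\sum_{m\text{ even}}b_m\big)=-e$, and the last
factor is not zero.

It remains to see that $\Sigma(r)=\sum_{m\text{ odd}}t_m=r+\cdots$ is not
zero. Its coefficients are non-negative, so $\Sigma(r_c)<2r_c$ suffices.
If this failed, then $4\kappa r_c\le2\kappa\Sigma(r_c)\le1$. Since
$g\le2\kappa$, we would have $r_c^2\le\frac1{16}$ and $2gr_c^2\le\frac14$.
Then $\Sigma(r_c)\le\frac{17}{16}\cdot\frac43\cdot\frac{16}{15}\,r_c<2r_c$,
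a contradiction.
\end{proof}

We can therefore solve (\ref{eq:linear}) inductively for $0<|r|<r_c$ and
$x_i\notin\cC$, keeping the $x_i$ outside the contour. The solutions are
holomorphic in $r$. As $r\to0$, the contours $\mathrm{Re}\,v=\text{const}$
have sizes and mutual distances of order $|r|$. On them $y$ and $\Delta$
are of order $|r|$, while the norm of $f\mapsto P\check f$ tends to $0$.
By induction the solutions grow at most like a power of $1/|r|$. They have
Laurent expansions at $r=0$, which coincide with the formal series
$\omega_{n,\fm}$ by Proposition~\ref{prop:unique}. In particular,
\emph{$\cN(\omega_{1,\fm})$ is a holomorphic function of $r^2$ on
$|r|<r_c$.}

We also need $\cN(f)$ in terms of the source. Let $\Pi$ be a primitive of
$f_*\,dx/x$ on $\bP^1\setminus\cC$. Since $f_*-g\check f_*-\frac12$ is odd
in $v$, so is
$$
\chi=\Pi-g\check\Pi-\tfrac12\xi+\text{const}
$$
for a suitable constant. Thus $\chi/\Delta$ is holomorphic near $\cC$, and
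(\ref{eq:fredholm}) implies
$\oint\chi\cdot(f-g\check f+S/\Delta)\,d\xi=0$. The integrals of $f\,d\xi$
and $\Pi f\,d\xi$ vanish, because these forms are holomorphic outside
$\cC$. For $g\ge1$ the integral of $(\Pi\check f+\check\Pi f)\,d\xi$
vanishes too, being the sum of the integrals of $\Pi\check f\,dx/x$ around
$\cC$ and $-\cC$. What remains is
\begin{equation}
\label{eq:adjoint}
\cN(f)=\frac1{\pi i}\oint\frac{\chi\,S}{\Delta}\,d\xi .
\end{equation}

Finally we locate the singularity in $T$. At $v=0$ write
$$
\xi=\xi_++\gamma v^2+\cdots,\qquad \Psi=\psi v-\beta v^3+\cdots,\qquad
\psi=1-\sum b_m ,
$$
and let a dot denote $d/dr$. For $0<r\le r_c$ the numbers $\beta$,
$\gamma$, $\dot\xi_+$ and $-\dot\psi$ are positive. Differentiating
(\ref{eq:leading}) at fixed $x$ gives $\partial_r\log y=(\dot T/T)f_*$.
The odd part of the left-hand side is $\dot\Psi-\dot\xi\,\Psi'/\xi'$, with
primes denoting $d/dv$. Comparing the poles at $v=0$, we get
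\begin{equation}
\label{eq:Tdot}
-4\alpha\gamma\,\dot T/T=\dot\xi_+\psi .
\end{equation}
For $g\ge1$ we know that $\alpha<0$. For $g=0$ a direct computation gives
$\dot T/T=2\psi\Psi'(\pi i)/r$, and hence
$\alpha=-r\dot\xi_+/\big(8\gamma\Psi'(\pi i)\big)<0$. In both cases $r_c$
is the first positive zero of $\dot T$. At $r=r_c$ the whole odd part
vanishes, and its coefficient of $v$ gives
$\dot\psi=-3\beta\dot\xi_+/(2\gamma)$. Thus
$\dot T/T\sim\psi\dot\psi/(6\alpha\beta)$ as $r\to r_c$.

From now on $\alpha,\beta,\gamma$ denote the values at $r_c$. Put
$T_c=T(r_c)$ and $s=\sqrt{\psi/\beta}$. We have found that
\begin{equation}
\label{eq:s}
s^4\sim K\,(1-T/T_c),\qquad K=-12\alpha/\beta>0 .
\end{equation}
Write $Q=r^2=T\Phi(Q)$. For $g=0$ we have $\Phi=(1-Q)^{-\ell(\ell+2)}$.
For $g\ge1$ let
$$
k(Q)=\frac{Q(1+Q)}{(1-Q)(1-2gQ+Q^2)},\quad\text{so that}\quad
\frac{2Q}{1-Q}+\nu k(Q)=\sum_{j\ge1}(\Lambda^j+\Lambda^{-j})Q^j .
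$$
Since $\theta(v_0)=2\prod_{j\ge1}(1+Q^j)^2$, formula (\ref{eq:curve1})
becomes
$$
\Phi=2^\nu\prod_{j\ge1}(1+Q^j)^{\nu(\Lambda^j+\Lambda^{-j})}\,
\exp\Big((4\kappa^2-\nu^2)\sum_{m\text{ odd}}\frac{k(Q^m)}m\Big).
$$
The exponents in the product are non-negative integers. So in all cases
$\Phi$ has non-negative coefficients, $\Phi(0)\ge1$ and $\Phi'(0)>0$. In
particular $T_c<1$. By singular inversion \cite[Theorem~VI.6]{FS}, $Q(T)$
continues analytically to a domain
\begin{equation}
\label{eq:domain}
|T|<T_c+\epsilon,\qquad T\ne T_c,\qquad
|\arg(1-T/T_c)|<\pi/2+\epsilon ,
\end{equation}
with a square root singularity at $T_c$. Its coefficients are positive, so
$|Q(T)|<r_c^2$ on this domain when $\epsilon$ is small. We arrive at the
following.

\begin{prop}
\label{prop:domain}
Every $\cN(\omega_{1,\fm})$ is holomorphic in $T$ on a domain
{\rm(\ref{eq:domain})}. As $T\to T_c$ in this domain, {\rm(\ref{eq:s})}
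holds and $|\arg s|\le\pi/6$.
\end{prop}

\section{The recursion at the critical point}
\label{sect:critical}

In this section $s\to0$ with $|\arg s|\le\pi/6$. We substitute
\begin{equation}
\label{eq:scaling}
\eps_1=\beta\gamma s^5e_1,\qquad \eps_2=\beta\gamma s^5e_2,\qquad
u=\frac{\beta s^4}{2\alpha}\,e_0 ,
\end{equation}
and all estimates and limits refer to a fixed coefficient in
$e_0,e_1,e_2$. We extend $\varpi_n$ to the variable $e_0$ by adding
$e_0/V_1$ to the right-hand side of (\ref{eq:rec}) when $n=1$.

For small $b>0$, let $\Gamma_b$ be the contour
$$
\mathrm{Re}\,v=b\,(|s|+|\mathrm{Im}\,v|),\qquad |\mathrm{Im}\,v|\le\pi,
$$
and let $\mathcal D_b$ be its closed exterior in the $x$-sphere. Put
$\rho(x)=\min(1,|x-x_+|^{1/2})$, and let $y_c\ne0$ be the value of $y$ at
$v=0$, $r=r_c$.

Near $v=0$ the function $\Psi$ is a unit times $v(\tilde s^2-v^2)$, with
$\tilde s\sim s$. Hence $\Delta/R$ has no zero inside $\Gamma_b$, and on
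$\Gamma_b$ we have
$$
\rho\asymp|s|+|\mathrm{Im}\,v|,\qquad |R|\asymp\rho,\qquad
|\Delta|\asymp\rho^3,\qquad |dx|\asymp\rho\,|dv|,
$$
$$
\partial_\xi\Psi=O(\rho),\qquad \chi=O(\rho),\qquad
y,\,y^*=y_c+O(\rho).
$$
Near $v=0$ we also have $|x(v)-x(v')|\asymp|v-v'|\,|v+v'|$. It follows that
$|x-\zeta|\ge C^{-1}(\rho(x)+\rho(\zeta))^2$ for $x\in\mathcal D_{2b}$ and
$\zeta\in\Gamma_b$. By Cauchy's estimate, a derivative $\partial_\xi$ costs
a factor $\rho^{-2}$ if we double $b$. By (\ref{eq:P}) and
Lemma~\ref{lem:invert}, the solution of (\ref{eq:fredholm}) satisfies, on
$\mathcal D_{2b}$,
\begin{equation}
\label{eq:bounds}
|P(S/\Delta)|\le\frac C{\rho(x)}\int_{\Gamma_b}\frac{|S|}{\rho^3}\,|dv|,
\qquad
|gP\check f|\le\frac C{\rho(x)}\int_{\Gamma_b}\frac{|S|}{\rho}\,|dv| .
\end{equation}
For the second bound, note that $|x-\zeta|$ is bounded below when $x$ is
near $-\cC$.

\begin{thm}
\label{thm:critical}
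For every small $b$ we have
$\omega_n=O\big(\prod_{i=1}^n|s|^4/\rho(x_i)\big)$ on $\mathcal D_b^{\,n}$.
If in addition $v_i=sV_i$ with $V_i$ bounded, then uniformly
$$
\omega_n=(\beta s^3)^n\big(\varpi_n(V_1,\dots,V_n)+o(1)\big).
$$
\end{thm}

\begin{proof}
The coefficient of $e_0$ in $\omega_1$ is $\beta s^4f_*/(2\alpha)$, for
which both claims are clear. For the others we use induction, and estimate
the source for $x\in\Gamma_b$ and $x_i\in\mathcal D_{2b}$. Put
$\rho=\rho(x)$ and $\Xi=|s|^4/\rho$, so that $\Xi=O(|s|^3)$. We suppress
the factor $|s|^4/\rho(x_i)$ that accompanies each $\sigma_i$. The summands
of $\cA$ and $\cB$ are bounded as follows.
\begin{enumerate}
\item In a term $\omega$, each argument $x$ contributes $O(\Xi)$, and each
argument $-x$ contributes $O(\rho\,\Xi)$.
\item Each $\eta\,\partial_\xi$ contributes a further factor
$O(|s|^5\rho^{-2})=O(\Xi)$.
\item The leading term
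$\mathcal K=\sum_i\sigma_i\eps_1\eps_2/[\xi_i-\xi]^2$ of
$\sum_i\sigma_i\phi(\xi_i-\xi+\eta)$ is $O(\Xi)$. Each higher order in
$\eps$ contributes a further $O(\Xi)$.
\item The terms $u$ and $\eta\,\partial_\xi\log y$ are $O(\rho\,\Xi)$.
Indeed, $\log y=\Psi+\frac12\log(yy^*)$, and $\log(yy^*)$ is holomorphic in
$x$ on a fixed neighborhood of $\cC$.
\end{enumerate}
We may change the source by a function that is holomorphic inside
$\Gamma_b$. So we replace $y^*$ by $-\Delta/2$ in the terms where it is
multiplied only by factors $\phi$. We also replace the term
$\eta(y+y^*)\partial_\xi\log y$ by $\eta(y+y^*)\partial_\xi\Psi$. Write
$\widehat\omega_j=\sum_{I'}\sigma_{I'}\omega_{j+|I'|}(x,\dots,x,x_{I'})$.
Apart from the term $uy^*$, which has been dealt with, the generating
series of the sources is then
\begin{equation}
\label{eq:source}
\eta(y+y^*)\partial_\xi\Psi-\tfrac12\Delta\mathcal K
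+y_c\big(\widehat\omega_2+\widehat\omega_1^2
+2\eta\,\partial_\xi\widehat\omega_1-\mathcal K\widehat\omega_1\big)
+O(\rho\,\Xi^2).
\end{equation}
The first two terms are $O(|s|^5\rho)$. The others are $O(\Xi^2)$, and
hence also $O(|s|^5\rho)$. Since $\int_{\Gamma_b}\rho^{-2}|dv|=O(1/|s|)$,
the bounds (\ref{eq:bounds}) give
$$
P(S/\Delta)=O\big(|s|^4/\rho(x_1)\big),\qquad
gP\check f=O\big(|s|^5/\rho(x_1)\big).
$$
As $b$ is arbitrary, this proves the first claim. It also shows that
$gP\check f$ does not contribute to the second.

For the second claim we may assume that $\arg s$ converges. With $v=sV$ and
$V$ bounded, we have
$$
\xi-\xi_+\sim\gamma s^2V^2,\qquad \Psi\sim\beta s^3J(V),\qquad
\Delta\sim2y_c\beta s^3J(V)
$$
on the contour. By (\ref{eq:scaling}) and the induction hypothesis, the
coefficient of $\sigma_I$ in (\ref{eq:source}), divided by
$y_c(\beta s^3)^{n+1}$, tends to $\cS_n(V,V_I)$. The bound $O(|s|^5\rho)$
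permits dominated convergence in (\ref{eq:P}). Therefore
$$
\frac{\omega_n}{(\beta s^3)^n}\longrightarrow
-\frac1{2\pi iV_1}\int\frac{\cS_n(V,V_I)\,V\,dV}{(1-V^2)(V_1^2-V^2)} .
$$
The limiting contour runs upward and has $1,V_1,\dots,V_n$ on its right.
These are the only poles on that side, and the integrand is $O(|V|^{-2})$
there. Closing the contour gives (\ref{eq:rec}).
\end{proof}

Now let $n=1$, and consider monomials of degree at least two in
$e_0,e_1,e_2$. The first two terms of (\ref{eq:source}) are absent, so the
source is $O(\Xi^2)$. The integrand of (\ref{eq:adjoint}) is thus
$O(|s|^8\rho^{-3})\,|dv|$, and dominated convergence applies again. Since
$\chi\sim4\alpha\gamma v$, the residue at $V=1$ gives
\begin{equation}
\label{eq:Nlimit}
\cN(\omega_1)=4\alpha\beta\gamma^2s^6\big(\cS_1(1)+o(1)\big)
\qquad\text{in degrees at least two.}
\end{equation}
The lowest terms of the recursion are
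$$
\varpi_1=\frac{e_0}V-\frac{(e_1+e_2)(3V+1)}{4V^2(V+1)}+\cdots,\qquad
\varpi_2=-\frac{e_1e_2}{4V_1V_2(V_1+V_2)^2}+\cdots,
$$
so the quadratic part of $\cS_1(1)$ is
$e_0^2-\frac32e_0(e_1+e_2)+E_2(e_1,e_2)$.

We use the transfer theorem \cite[Theorem~VI.3]{FS}. It says that if a
function is holomorphic on (\ref{eq:domain}) and equals
$(C+o(1))(1-T/T_c)^{-a}$ at $T_c$, with $a>0$, then its $n$-th coefficient
is $(C+o(1))\,n^{a-1}T_c^{-n}/\Gamma(a)$. Put
$$
A_0=-4\alpha\beta\gamma^2K^{3/2},\qquad B=\frac1{\beta\gamma K^{5/4}} .
$$
By (\ref{eq:s}) and (\ref{eq:scaling}),
$$
e_i\sim B\eps_i\,(1-T/T_c)^{-5/4}\quad(i=1,2),\qquad
e_0\sim-\tfrac16u\,(1-T/T_c)^{-1}.
$$
For $N\ge2$, formula (\ref{eq:Fn}) follows from (\ref{eq:N}) and
(\ref{eq:Nlimit}) at $u=0$. For $N=0$ we take the coefficient of $u^2$, and
for $N=1$ that of $u$. They give the constants
$$
\frac{2/36}{\Gamma(1/2)}=\frac{2/27}{\Gamma(-3/2)}
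\qquad\text{and}\qquad
\frac{1/4}{\Gamma(3/4)}=\frac{-1}{\Gamma(-1/4)},
$$
in agreement with $E_0$ and $E_1$. Thus (\ref{eq:Fn}) holds for all $N$, and
Proposition~\ref{prop:reduction} applies.

\section{The Brownian sphere and the $\psi$-class intersection numbers}
\label{sect:law}

It remains to show that (\ref{eq:moments}) defines a probability law, and
to identify $X$ and $X-Y$. The limit moments do not depend on $(g,p)$, so
we are free to compute them for $g=0$ and $p=3$. In genus zero the sum over
partitions can be written as a sum over vector bundles on $\bP^1$
(cf.\ \cite{Moz,MS}), which is the generating series of a symmetric quiver.

\begin{prop}
\label{prop:brownian}
There is exactly one probability law on $\bR^2$ with the moments
{\rm(\ref{eq:moments})}. Both of its marginals are the law of
$3\cdot2^{1/4}D$.
\end{prop}

\begin{proof}
Let $d=(d_0,d_1,\dots)$ run over the finitely supported sequences of
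non-negative integers, and put
$$
\mathsf A(x_0,x_1,\dots)=\sum_d\prod_{i\ge0}
\frac{q^{d_i(d_i-1)+d_id_{i+1}}\,x_i^{d_i}}{(1-q)(1-q^2)\cdots(1-q^{d_i})}.
$$
For $(g,p)=(0,3)$ we have $\Omega=\mathsf A(T,Tt,Tt^2,\dots)$. This is the
formula of Carlsson and Mellit \cite{CM} for
$\nabla^ke_n[\mathsf{XY}/(1-q)(1-t)]$, with $k=3$ and
$\mathsf X=\mathsf Y=1$. The series $\mathsf A$ belongs to the quiver with
two loops at each vertex $i\ge0$ and one arrow in each direction between
neighbors. Efimov's theorem \cite{Efi} states that its plethystic logarithm
has the form
$$
\mathrm{Log}\,\mathsf A=\frac1{q-1}\sum_{d\ne0}(-1)^{|d|}
\mathrm{DT}_d(q)\,x^d,
$$
where the $\mathrm{DT}_d$ are Laurent polynomials with non-negative
coefficients. They are invariant under translation of $d$, and vanish
unless the support of $d$ is an interval. Hence
$$
(1+t+\cdots+t^{n-1})H_n=\sum_{|d|=n,\ d_0>0}\mathrm{DT}_d(q)\,t^{\sum id_i}
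$$
has non-negative coefficients. The factor on the left does not affect limit
moments at the scale $n^{5/4}$. We thus have probability measures whose
moments converge to (\ref{eq:moments}). They are tight, and any limit point
has these moments.

To find the moments of $Y$, we use the term $k=1$ of (\ref{eq:Hn}) at
$q=1$. Let
$$
\mathsf F=\sum_d\mathsf F_dx^d=\lim_{q\to1}(q-1)\log\mathsf A(-x),\qquad
\mathsf R_i=\exp\Big(x_i\frac{\partial\mathsf F}{\partial x_i}\Big),\qquad
\mathsf R_{-1}=1 .
$$
Give each $d$ with $|d|=n$ and $d_0>0$ the weight $\mathsf F_d$. By
Proposition~\ref{prop:reduction}, the normalized moments of
$\sum id_i/(Bn^{5/4})$ converge to those of $Y$.

The difference $\mathsf A-\mathsf A(\dots,qx_i,\dots)$ equals
$x_i\,\mathsf A(\dots,qx_{i-1},q^2x_i,qx_{i+1},\dots)$. Letting $q\to1$, we
get
$$
\mathsf R_i=1+x_i\mathsf R_{i-1}\mathsf R_i^2\mathsf R_{i+1},\qquad
\sum_d|d|\,\mathsf F_dx^d=\sum_i\log\mathsf R_i
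=\sum_i\sum_{k\ge1}
\frac{(x_i\mathsf R_{i-1}\mathsf R_i\mathsf R_{i+1})^k}k .
$$
So $\mathsf R_i$ counts quaternary trees with non-negative labels and root
label $i$, in which the four possible children of a vertex change the label
by $-1,0,0,1$. The condition $d_0>0$ makes the least label $0$. Thus
$\sum id_i$ is the sum of the labels, measured from their minimum, of a
quaternary tree with $n$ vertices. The tree has weight $1/k$, where $k$ is
the number of vertices on the path from the root through second children.

The uniform quaternary tree is a conditioned Galton--Watson tree with
offspring variance $3/4$. Its increments are bounded and globally centered,
with global variance $1/2$. By Marckert's theorem \cite{Mar}, its labels in
depth-first order, divided by $n^{1/4}$, converge in law in the uniform
topology to
$$
(1/2)^{1/2}\big(2/\sqrt{3/4}\big)^{1/2}Z=2^{1/2}3^{-1/4}Z .
$$
So the sum, divided by $n^{5/4}$, converges in law to $2^{1/2}3^{-1/4}D$.

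The weight $1/k$ does not change this limit. Indeed, $k$ is tight. Given
$k$, there are $3k$ subtrees attached to the path. The number of quaternary
trees is asymptotic to a constant times $n^{-3/2}(256/27)^n$, so one of the
subtrees contains all but a tight number of the vertices. That subtree is
uniform given its size.

Since all moments are bounded, they converge to the moments of the weak
limit. For $\ell=1$, Section~\ref{sect:curve} gives $r_c=\frac12$,
$\alpha=-\frac18$, $\beta=1$ and $\gamma=2$. Hence $1/B=2(3/2)^{5/4}$, and
$Y$ has the moments of $3\cdot2^{1/4}D$. So does $X$, because $E$ is
symmetric in $e_1,e_2$. The range of $Z$ has all exponential moments
\cite{Del}. Therefore (\ref{eq:moments}) converges everywhere and determines
the joint law.
\end{proof}

\begin{rem}
The first moment provides a check on the constants. Our formulas give
$\bE[-\min Z]=\bE D=3\cdot2^{1/4}\Gamma(5/4)/\sqrt\pi$. This is the value
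computed in \cite{Del}, after the change of normalization of the excursion.
\end{rem}

\begin{prop}
\label{prop:psi}
The odd moments of $X-Y$ vanish, and its even moments are given by
{\rm(\ref{eq:psi})}.
\end{prop}

\begin{proof}
Put $e_1=-e_2=2\hbar$. Let
$\cF=\sum_h\hbar^{2h-2}\la\exp\sum_k t_k\tau_k\ra_h$ be the generating
series of the $\psi$-class intersection numbers, and let
$$
\nabla(V)=-\hbar^2\sum_{k\ge0}\frac{(2k+1)!!}{V^{2k+3}}
\frac{\partial}{\partial t_k},\qquad
j(V)=V-\sum_{k\ge0}\frac{t_kV^{2k-1}}{(2k-1)!!}.
$$
The Witten--Kontsevich theorem in its Virasoro form \cite{DVV,Kon,Wit}
states that
\begin{equation}
\label{eq:vir}
\big(j(V)+\nabla(V)\cF\big)^2+\nabla(V)^2\cF+\frac{\hbar^2}{4V^4}
\end{equation}
contains no negative power of $V$. We evaluate at $t_2=3$, with all other
$t_k=0$, where $j=J$. We claim that
$$
\varpi_n=\nabla(V_1)\cdots\nabla(V_n)\cF
+\frac{\delta_{n,2}\,\hbar^2}{V_1V_2(V_1+V_2)^2}.
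$$
To see this, form $\cS_n$ from these functions and apply
$\prod_{i\in I}\nabla(V_i)$ to (\ref{eq:vir}). Since
$$
\nabla(V_i)j(V)=\frac{\hbar^2}{VV_i(V+V_i)^2}
+\frac{2\hbar^2}{(V^2-V_i^2)^2},
$$
we find that $2J(V)\varpi_n(V,V_I)+\cS_n(V,V_I)$ is a rational function of
$V^2$ with poles only at the $V_i^2$. It is bounded at infinity, so it
contributes zero to the sum of residues in (\ref{eq:rec}). We may therefore
replace $\cS_n$ there by $-2J\varpi_n$, and the residue at $V_1$ returns
$\varpi_n$. This proves the claim.

For $n=1$ the rational function is a constant. Comparing its values at
$V=1$ and $V=\infty$, we obtain
$$
\cS_1(1)=2\hbar^2\frac{\partial\cF}{\partial t_0}
=2\sum_{h\ge1}\hbar^{2h}\frac{3^{3h-2}}{(3h-2)!}
\la\tau_0\tau_2^{3h-2}\ra_h .
$$
Substitution in (\ref{eq:moments}) gives the result.
\end{proof}

Theorem~\ref{thm:main} follows from Propositions~\ref{prop:reduction},
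\ref{prop:brownian} and \ref{prop:psi}.

\begin{thebibliography}{99}

\bibitem{BGG} A.~Borodin, V.~Gorin and A.~Guionnet, \emph{Gaussian
asymptotics of discrete $\beta$-ensembles}, Publ. Math. IH\'ES
\textbf{125} (2017).

\bibitem{BG} G.~Borot and A.~Guionnet, \emph{Asymptotic expansion of
$\beta$ matrix models in the one-cut regime}, Comm. Math. Phys.
\textbf{317} (2013).

\bibitem{CGMPS} N.~Caporaso, L.~Griguolo, M.~Mari\~no, S.~Pasquetti and
D.~Seminara, \emph{Phase transitions, double-scaling limit, and
topological strings}, Phys. Rev. D \textbf{75} (2007).

\bibitem{CM} E.~Carlsson and A.~Mellit, \emph{A combinatorial formula for
the nabla operator}, arXiv:2012.07773.

\bibitem{CE} L.~Chekhov and B.~Eynard, \emph{Matrix eigenvalue model:
Feynman graph technique for all genera}, J. High Energy Phys. (2006).

\bibitem{CDP} W.-Y.~Chuang, D.-E.~Diaconescu and G.~Pan,
\emph{Wallcrossing and cohomology of the moduli space of Hitchin pairs},
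Commun. Number Theory Phys. \textbf{5} (2011).

\bibitem{Del} J.-F.~Delmas, \emph{Computation of moments for the length of
the one dimensional ISE support}, Electron. J. Probab. \textbf{8} (2003).

\bibitem{DVV} R.~Dijkgraaf, E.~Verlinde and H.~Verlinde, \emph{Loop
equations and Virasoro constraints in non-perturbative two-dimensional
quantum gravity}, Nuclear Phys. B \textbf{348} (1991).

\bibitem{Efi} A.~I.~Efimov, \emph{Cohomological Hall algebra of a
symmetric quiver}, Compos. Math. \textbf{148} (2012).

\bibitem{Eyn} B.~Eynard, \emph{All order asymptotic expansion of large
partitions}, J. Stat. Mech. (2008).

\bibitem{EK} B.~Eynard and C.~Kristjansen, \emph{More on the exact
solution of the $O(n)$ model on a random lattice and an investigation of
the case $|n|>2$}, Nuclear Phys. B \textbf{466} (1996).

\bibitem{FS} P.~Flajolet and R.~Sedgewick, \emph{Analytic combinatorics},
Cambridge University Press, 2009.

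\bibitem{HRV1} T.~Hausel and F.~Rodriguez-Villegas, \emph{Mixed Hodge
polynomials of character varieties}, Invent. Math. \textbf{174} (2008).

\bibitem{HRV2} T.~Hausel and F.~Rodriguez-Villegas, \emph{Cohomology of
large semiprojective hyperk\"ahler varieties}, Ast\'erisque \textbf{370}
(2015).

\bibitem{Kon} M.~Kontsevich, \emph{Intersection theory on the moduli space
of curves and the matrix Airy function}, Comm. Math. Phys. \textbf{147}
(1992).

\bibitem{LG} J.-F.~Le~Gall, \emph{Uniqueness and universality of the
Brownian map}, Ann. Probab. \textbf{41} (2013).

\bibitem{Mar} J.-F.~Marckert, \emph{The lineage process in Galton--Watson
trees and globally centered discrete snakes}, Ann. Appl. Probab.
\textbf{18} (2008).

\bibitem{Mel} A.~Mellit, \emph{Poincar\'e polynomials of moduli spaces of
Higgs bundles and character varieties (no punctures)}, Invent. Math.
\textbf{221} (2020).

\bibitem{Moz} S.~Mozgovoy, \emph{Solutions of the motivic ADHM recursion
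formula}, Int. Math. Res. Not. (2012).

\bibitem{MO} S.~Mozgovoy and R.~O'Gorman, \emph{Counting twisted Higgs
bundles}, arXiv:1901.02439.

\bibitem{MS} S.~Mozgovoy and O.~Schiffmann, \emph{Counting Higgs bundles
and type $A$ quiver bundles}, Compos. Math. \textbf{156} (2020).

\bibitem{Nak} H.~Nakajima, \emph{Lectures on Hilbert schemes of points on
surfaces}, American Mathematical Society, 1999.

\bibitem{Nek} N.~Nekrasov, \emph{BPS/CFT correspondence: non-perturbative
Dyson--Schwinger equations and $qq$-characters}, J. High Energy Phys.
(2016).

\bibitem{Rei} M.~Reineke, \emph{Cohomology of noncommutative Hilbert
schemes}, Algebr. Represent. Theory \textbf{8} (2005).

\bibitem{Sch} O.~Schiffmann, \emph{Indecomposable vector bundles and
stable Higgs bundles over smooth projective curves}, Ann. of Math.
\textbf{183} (2016).

\bibitem{Wit} E.~Witten, \emph{Two-dimensional gravity and intersection
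theory on moduli space}, Surveys in Differential Geometry \textbf{1}
(1991).

\end{thebibliography}

\end{document}
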